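\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sh}{\mathit{sh}}
\newcommand{\mush}{\mu\mathit{sh}}
\newcommand{\ssu}{\mathit{ss}}
\newcommand{\Null}{\mathit{Null}}
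\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\title{Sheaf quantization in topological contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the microlocal theory of sheaves to manifolds whose transition maps are uniform limits of contactomorphisms. By specializing sheaves along such limits, we show that the third integral Stiefel--Whitney class of any such manifold vanishes. In particular, a closed smooth manifold of dimension at most seven carries a topological contact structure only if it carries a smooth one.
\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

Symplectic and contact structures are defined by differential forms. Yet by the rigidity theorem of Eliashberg and Gromov, and its contact counterpart (see \cite{MSp}), a diffeomorphism which is a uniform limit of structure preserving maps again preserves the structure. One may therefore try to do the geometry without derivatives.

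Give $\R^{2n+1}$, $n\ge 1$, its standard cooriented contact structure. A homeomorphism between open subsets is a \emph{contact homeomorphism} if, near each point, it is a uniform limit of coorientation preserving contact embeddings. Nothing is asked of the conformal factors. A \emph{topological contact structure} on a topological manifold is a maximal atlas whose transition maps are contact homeomorphisms. The first question about this notion is which manifolds admit one.

For smooth structures, the answer is known: a closed manifold is contact as soon as its tangent bundle reduces to $U(n)$ \cite{BEM}. After orientability, the first obstruction to such a reduction is the integral Stiefel--Whitney class $W_3=\beta w_2$. It rules out, for instance, the Wu manifold $SU(3)/SO(3)$. A topological contact atlas, however, determines no hyperplane field, since the derivatives of the approximating maps need not converge.

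In the symplectic case the question goes back to Hofer, who asked it for spheres \cite[Problem 41]{MS}. Joksimovi\'c answered it for Lipschitz atlases \cite{Jok}. Cristofaro-Gardiner and Zhang found obstructions in dimension four by producing a Lipschitz structure \cite{CZ}; in odd dimensions this gives nothing, as every manifold there has one \cite{Sul}. To our knowledge, orientability is the only obstruction to a topological contact structure which has been known.

\vspace{2mm}

Here we show that the first smooth obstruction survives.

\begin{theorem}\label{thm: main}
If $M$ admits a topological contact structure, then $W_3(M)=0$.
\end{theorem}

This settles the existence problem for closed smooth manifolds through dimension seven.

\begin{corollary}\label{cor: existence}
For a closed smooth manifold $M$ of dimension $3$, $5$ or $7$, the following are equivalent:
\begin{enumerate}
\item $M$ admits a topological contact structure;
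\item $M$ is orientable and $W_3(M)=0$;
\item $M$ admits a smooth cooriented contact structure.
\end{enumerate}
In every odd dimension at least five, there is a closed simply connected smooth manifold with no topological contact structure.
\end{corollary}

\begin{remark}
In dimensions $4k+1$, a contact embedding preserves the coorientation exactly when it preserves the orientation. So for orientable manifolds of these dimensions, nothing changes if coorientations are dropped from the definition. From dimension nine on there are further smooth obstructions, which we do not treat. Nor do we claim that a given topological contact atlas contains a smooth one.
\end{remark}

To explain the proof, let us recall some ideas of Nadler and Shende \cite{NS}. An open subset $W$ of a cosphere bundle $S^*X$ has a category $\mush^{pre}(W)$, the quotient of sheaves on $X$ by those whose microsupport misses $W$. Contact transformations act locally on these categories \cite{KS,GKS}, but only up to an invertible coefficient. Gluing them over a contact manifold thus requires a choice of \emph{Maslov data}, and produces a sheaf of categories $\mush$.

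The central device of \cite{NS} is \emph{gapped specialization}. One transports sheaves along a degenerating family of contactomorphisms and passes to the limit. No morphisms are lost, provided the microsupports keep a definite Reeb distance from one another. To apply this microlocally, one first replaces a Legendrian by a double which bounds an actual sheaf.

We apply this scheme to a sequence of contactomorphisms converging to a homeomorphism. The theorems of \cite{NS} cannot be quoted for this, as they require the limiting microsupport to be sufficiently isotropic. Instead we follow doubled cotangent fibers, for which the gap comes from uniform convergence alone. The result is:

\begin{theorem}[see Theorem \ref{thm: specialization} and Proposition \ref{prop: gerbe}]\label{thm: intro local}
Near any point, a contact homeomorphism $\varphi$ induces equivalences $\mush^{pre}(W)\simeq\mush^{pre}(\varphi W)$ of categories of sheaves of spectra, compatible with restriction in $W$. Their germ is unique up to a shift.
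\end{theorem}

It follows that Maslov data, and the sheaf $\mush$, make sense on topological contact manifolds. The first obstruction to Maslov data is a cohomology class, from which we deduce Theorem \ref{thm: main}.

\begin{theorem}\label{thm: maslov}
A topological contact manifold $M$ carries a class $\mu\in H^2(M;\Z)$ with the following properties.
\begin{enumerate}
\item {\bf Invariance.} It is preserved by contact homeomorphisms.
\item {\bf Comparison.} For a smooth contact structure $\xi$, we have $\mu=2c_1(\xi)$.
\item {\bf Parity.} If $a\in H_2(M;\Z)$ and $\langle\mu,a\rangle=0$, then $\langle w_2(M),a\rangle=0$.
\end{enumerate}
\end{theorem}

In particular, contact homeomorphisms between smooth contact manifolds preserve $2c_1$.

\begin{remark}
The closest earlier work is that of Asano, Ike, Kuo and Li \cite{AIKL}. They prove that $C^0$-small contactomorphisms of a cosphere bundle have quantizations close to the identity, with no control of conformal factors. They use this to quantize global limits of contactomorphisms, and to show that the Maslov data of Legendrians is preserved. For an atlas one needs a local statement, since the approximating maps are uncontrolled outside a small set. This is Proposition \ref{prop: slab}, whose proof is different. Forming the limit as a telescope is an idea of Asano--Ike and Guillermou--Viterbo \cite{AI,GV}. For other rigidity properties of contact homeomorphisms, see \cite{Ush,DS}.
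\end{remark}

The parity statement needs a further ingredient, which relates the categories to the topology of $M$. We consider natural transformations from the identity to the exchange of factors on $M\times M$. They form a sheaf of spheres on the diagonal, and composition shows that this sheaf is nearly a square root of the normal spherical fibration (Proposition \ref{prop: halving}). Steenrod squares then constrain $w_2$. This construction is modelled on the twisted sectors of a symmetric product \cite{FG} and on the equivariant pair-of-pants product \cite{Sei}.

\vspace{2mm}
{\bf Sheaf conventions.} We write $\sh(X)$ for the $\infty$-category of sheaves of spectra on a manifold $X$, and $\bS$ for the sphere spectrum. For $Z\subset X$ locally closed, $\bS_Z$ is the constant sheaf on $Z$ extended by zero. The microsupport at infinity of $F$ is $\ssu(F)\subset S^*X$. All $\Hom$ and $\Nat$ are spectra. On a vector space, $*$ is convolution with proper supports.

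We use the microsupport estimates of \cite[\S5.4]{KS} and the four facts below. For their validity with spectral coefficients, see \cite{RS,JT,NS,Zha}.
\begin{enumerate}
\item[(A)] Sheaves microsupported in a given closed set are stable under limits and colimits \cite[\S\S3--4]{Zha}.
\item[(B)] Let $\gamma$ be a closed convex cone in a vector space, $\gamma^\circ$ its dual cone, and $F$ a compactly supported sheaf. The cone of $\bS_\gamma*F\to F$ has no microsupport in the interior of $\gamma^\circ$. It vanishes if all covectors in $\ssu(F)$ lie in $\gamma^\circ$ \cite[Prop.~3.5.4, 5.2.3]{KS}.
\item[(C)] If $g$ is the time one map of a compactly supported contact isotopy of $S^*X$, the isotopy determines an autoequivalence $K$ of $\sh(X)$ with $\ssu(KF)=g(\ssu(F))$ \cite{GKS}.
\item[(D)] We have $\sh(X)\otimes\sh(Y)=\sh(X\times Y)$, and colimit preserving functors $\sh(X)\to\sh(Y)$ are the same as integral kernels on $X\times Y$ \cite[\S3]{KSZ}.
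\end{enumerate}

\section{Propagation and cutoff}

Let $X=\R^n\times\R$, with coordinates $(x,t)$. Let $V\subset S^*X$ be the locus of covectors $\xi\,dx+\tau\,dt$ with $\tau>0$. Setting $p=-\xi/\tau$ identifies $V$ with $\R^{2n+1}$, with contact form $dt-p\,dx$. We write $\pi:V\to X$ for the projection, $T_c$ for translation by $c$ in $t$, and
$$B(r)=\{|x|,|p|,|t|<r\}\subset V.$$
For $Z\subset V$ and $\delta\ge0$, let $Z^\delta$ be the union of the closed Euclidean $\delta$-balls about points of $Z$. It is open if $Z$ is open, and compact if $Z$ is compact.

The maps $(x,t)\mapsto(\rho x+a,\ \rho^2t+b\cdot x+c)$, with $\rho>0$, act on $\sh(X)$ and on $V$. We call them \emph{affine symmetries}. They can carry the origin to any point of $V$, and $B(r)$ into any neighborhood of that point.

\subsection{The category of an open set}

For $W\subset V$ open, let $\Null(W)\subset\sh(X)$ consist of the sheaves with $\ssu(F)\cap W=\emptyset$. Let $\cC(W)$ be its left orthogonal. By (A), the inclusion $j_W:\cC(W)\to\sh(X)$ has a colimit preserving right adjoint, and $\Null(W)$ is the right orthogonal of $\cC(W)$. We write $P_W\to\id$ for the resulting projector onto $\cC(W)$. It identifies
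$$\mush^{pre}(W)=\sh(X)/\Null(W)\simeq\cC(W),$$
and the restriction maps of $\mush^{pre}$ with the right adjoints to the inclusions $\cC(W')\subset\cC(W)$.

Since $\Null(\bigcup W_i)=\bigcap\Null(W_i)$, the category $\cC(\bigcup W_i)$ is generated under colimits by the $\cC(W_i)$. We say an autoequivalence $K$ of $\sh(X)$ \emph{quantizes} a homeomorphism $g$ of $S^*X$ preserving $V$ if $\ssu(KF)=g(\ssu(F))$ for all $F$. In this case $K\cC(W)=\cC(gW)$.

\begin{definition}
We write $F\sim_WF'$ if $F$ and $F'$ are joined by a chain of morphisms whose fibers lie in $\cC(W)$.
\end{definition}

\subsection{Gaps}

The following lemma is the form in which gappedness will enter. It says that moving a sheaf does not change its morphisms to another, as long as their microsupports stay apart.

\begin{lemma}\label{lem: gap}
Let $H\in\sh(X)$ have compact support. Let $E\in\sh(X)$ be supported in a compact convex set $D$, with $\Gamma(X,E)=0$. If $z+\ssu(H)\subset W$ for all $z\in D$, then $E*H\in\cC(W)$.
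\end{lemma}
\begin{proof}
As $\ssu(H)$ is compact, the hypothesis persists on a convex open neighborhood $D'$ of $D$. Let $G\in\Null(W)$. Write $q_1,q_2,a:X\times X\to X$ for the projections and the sum. Then $\Hom(E*H,G)=\Hom(E,G')$, where
$$G'=q_{1*}\mathcal{H}om(q_2^*H,a^!G).$$
By \cite[Prop.~5.4.14, 5.4.4]{KS}, a nonzero covector in the microsupport of $G'$ at $z$ would give a point of $(z+\ssu(H))\cap\ssu(G)$. Thus $G'$ is constant on $D'$, and so is the $!$-pullback of a spectrum $N$. We get $\Hom(E,G')=\Hom(\Gamma_c(D',E),N)=0$.
\end{proof}

Suppose $H$ has compact support and $\ssu(H)\subset V$. Applying (B) to the vertical ray gives $\bS_{[0,\infty)}*H\simeq H$, where intervals are placed on the $t$-axis. So for $c\ge0$ there is a fiber sequence
$$\bS_{[0,c)}*H\longrightarrow H\xrightarrow{\ \kappa_c\ }T_cH.$$

\begin{lemma}\label{lem: torsion}
Suppose $T_s(\ssu(H))\subset W$ for $0\le s\le c$. Then $H\sim_WT_cH$. If moreover $\kappa_c=0$, then $H\in\cC(W)$.
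\end{lemma}
\begin{proof}
The first term of the sequence lies in $\cC(W)$ by Lemma \ref{lem: gap}. If $\kappa_c=0$, then $H$ is a retract of it.
\end{proof}

\subsection{Doubling a fiber}

Consider the cone $\gamma=\{t\ge|x|\}\subset X$ and its truncation
$$Q=\bS_{\gamma\cap\{t<1\}}.$$
The microsupport of $Q$ lies over the boundary of its support. It also lies in $\{|p|\le1\}$, since this holds for the constant sheaves on the convex sets $\gamma$ and $\gamma\cap\{t\ge1\}$. One should think of $\ssu(Q)$ as a disk in the cotangent fiber at the origin, closed up by a second sheet as in the doubling of \cite[\S7]{NS}.

Put $A=\{|x|,|t|<\frac1{10}\}\subset X$, and define a functor
$$C(F)=Q*F_A.$$
The maps $Q\to\bS_\gamma\to\bS_{\{0\}}$ and $F_A\to F$ give a transformation $C\to\id$.

\begin{lemma}\label{lem: cutoff}
\hfill
\begin{enumerate}
\item If $E$ is supported in $\overline A$, then $Q*E$ lies in $\cC(B(3))$, is supported in $\pi(B(3))$, and is microsupported in $B(3)$.
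\item For any $F$, the cone of $C(F)\to F$ lies in $\Null(B(\frac1{10}))$.
\end{enumerate}
Consequently there are transformations $P_{B(1/10)}\to C\to P_{B(3)}$ over the identity.
\end{lemma}
\begin{proof}
The sheaf $Q*E$ is supported in $\{|x|\le1.1,\ -0.1\le t\le1.1\}$. Any covector in its microsupport occurs in that of $Q$, so has $|p|\le1$. For $c=1.3$, the sheaves $Q*E$ and $T_c(Q*E)$ have disjoint supports, so $\kappa_c=0$. Now (1) follows from Lemma \ref{lem: torsion}.

For (2), factor the map as $Q*F_A\to\bS_\gamma*F_A\to F_A\to F$. The first arrow is an isomorphism over $\{t<0.9\}$, and the last over $A$. By (B), the cone of the middle arrow has no microsupport in $\{|p|<1\}$.

Finally, (2) gives $P_{B(1/10)}\simeq P_{B(1/10)}C\to C$, and (1) gives $C\simeq P_{B(3)}C\to P_{B(3)}$.
\end{proof}

\begin{corollary}\label{cor: supports}
Any $F\in\cC(W)$ is supported in $\overline{\pi(W)}$ and microsupported in $\overline W$.
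\end{corollary}
\begin{proof}
By the lemma, each $F\in\cC(B(\frac1{10}))$ is a retract of $C(F)$. Cover $W$ by affine images of $B(\frac1{10})$ for which the corresponding images of $B(3)$ lie in $W$. We see that $\cC(W)$ is generated by sheaves supported in $\pi(W)$ and microsupported in $W$. Conclude by (A).
\end{proof}

\begin{definition}
A \emph{test pair} $(Q',y)$ is an affine image $Q'$ of $Q$, together with an interior point $y$ of its support. An open set $W$ \emph{avoids} $y$ if $y\notin\overline{\pi(W)}$.
\end{definition}

Every nonempty open $U\subset V$ has a test pair with $Q'\in\cC(U)$. We have $Q'_y=\bS$, and small neighborhoods of $\ssu(Q')$ avoid $y$. If $W$ avoids $y$ and $F\sim_WF'$, then $F_y\simeq F'_y$ by Corollary \ref{cor: supports}.

\section{Functors of small displacement}

We show here that a functor which moves microsupports only slightly is close to tensoring with a fixed spectrum.

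\begin{definition}
Let $U\subset V$ be bounded and open, and let $\delta\ge0$. A colimit preserving functor $\Phi:\cC(U)\to\sh(X)$ is \emph{$\delta$-local} if
$$\Phi\,\cC(W)\subset\cC(W^\delta)\qquad\text{and}\qquad\ssu(\Phi F)\subset\ssu(F)^\delta$$
for all open $W\subset U$ and all $F\in\cC(U)$.
\end{definition}

\begin{example}
Suppose $K$ quantizes $g$, and $g$ moves points of $\overline U$ by at most $\delta$. Then $K$ is $\delta$-local on $\cC(U)$. This holds whatever $g$ does outside $\overline U$, and whatever its conformal factor.
\end{example}

\begin{proposition}\label{prop: slab}
Let $\Phi$ be $\delta$-local on $\cC(B(3))$, with $\delta\le10^{-3}$. There is a spectrum $N(\Phi)$ and a natural transformation
$$\Phi F\longrightarrow N(\Phi)\otimes T_{2\delta}F,\qquad F\in\cC(B(\tfrac1{20})),$$
whose fiber lies in $\cC(W)$ for every open $W\supset\ssu(F)^{7\delta}$. In particular, $\Phi F\sim_WN(\Phi)\otimes F$ for such $W$. If $\delta=0$, the transformation is an isomorphism.
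\end{proposition}
\begin{proof}
By Lemma \ref{lem: cutoff}, $E\mapsto\Phi(Q*E)$ is a colimit preserving functor $\sh(A)\to\sh(X)$. Let $\cK\in\sh(A\times X)$ be its kernel. The restriction of $\cK$ to $\{z\}\times X$ is $\Phi Q_z$, where $Q_z$ is the translate of $Q$ by $z$. We study $\cK$ over $A\times Y$, where $Y=\{t<\frac12\}$. For $z=(x_1,t_1)$ and $y=(x,t)$, put
$$u(z,y)=t-t_1-|x-x_1|.$$

\vspace{1mm}
\emph{Step 1: on $A\times Y$, the kernel is locally constant where $|u|>2\delta$.}
Let $(z_0,y_0)$ be such a point. The boundary of the support of $Q_{z_0}$ lies in $\{u(z_0,\cdot)=0\}\cup\{t\ge0.9\}$, and $u(z_0,\cdot)$ is $\sqrt2$-Lipschitz. So $y_0$ has distance greater than $\delta$ from $\pi(\ssu(Q_{z_0}))$. We may therefore choose a closed ball $D\subset A$ about $z_0$, an open set $W_1\subset B(3)$ containing $\ssu(Q_z)$ for all $z\in D$, and an open ball $Y'$ about $y_0$ disjoint from the closure of $\pi(W_1^\delta)$.

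For $z\in D$, Lemma \ref{lem: gap} gives $Q*\bS_{D\setminus z}\in\cC(W_1)$. Its image under $\Phi$ lies in $\cC(W_1^\delta)$, so vanishes on $Y'$. Thus, for the projection $q:D\times Y'\to Y'$, the restriction map
$$q_*(\cK|_{D\times Y'})\longrightarrow\cK|_{\{z\}\times Y'}$$
is an isomorphism for every $z\in D$. It follows that $q^*q_*\cK\to\cK$ is an isomorphism on stalks over $D\times Y'$. Moreover $q_*\cK\simeq\Phi Q_{z_0}$ has no microsupport over $Y'$, so is constant. This proves the claim.

\vspace{1mm}
\emph{Step 2: the transformation.}
Each $\Phi Q_z$ has compact support, and the region $\{u<-2\delta\}$ is stable under decreasing $t$. So $\cK$ vanishes there. The region $O=\{u>2\delta\}\subset A\times Y$ is convex and nonempty, so $\cK$ is constant on it. Let $N=N(\Phi)$ be its value. By convexity, the $*$-pushforward of $\cK|_O$ to $A\times Y$ is constant on the closure of $O$. We obtain a fiber sequence on $A\times Y$,
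\begin{equation}\label{eq: slab}
\cR\longrightarrow\cK\longrightarrow N\otimes\bS_{\{u\ge2\delta\}},
\end{equation}
with $\cR$ supported in $\{|u|\le2\delta\}$.

Apply these kernels to $F\in\cC(B(\frac1{20}))$, which is supported in $A$ and microsupported in $\{|p|\le1\}$. By (B), we have $\bS_\gamma*F\simeq F$. So the last kernel gives $N\otimes T_{2\delta}F$ on $Y$. The middle kernel gives $\Phi(Q*F)$. The cone $G$ of $Q*F\to F$ lies in $\cC(B(3))$ and vanishes on $\{t<0.9\}$. Hence $\Phi G$ has compact support and no microsupport over $Y$, so it vanishes on $Y$. Thus the middle kernel gives $\Phi F$ on $Y$.

Both $\Phi F$ and $T_{2\delta}F$ are supported in a compact subset of $A\subset Y$, independent of $F$. So the resulting map extends by zero to a natural transformation of sheaves on $X$. Write $R(F)$ for its fiber.

\vspace{1mm}
\emph{Step 3: the fiber.}
Fix $z$ and $x$, and restrict \eqref{eq: slab} to the corresponding vertical line. Since $\ssu(\Phi Q_z)\subset V$, the restriction is noncharacteristic for $\Phi Q_z$. So the last two terms, and hence the first, have microsupport in $\{\tau\ge0\}$ on this line. If $\delta=0$, then $\cR$ is supported at one point of the line, which forces it to vanish. This proves the last assertion.

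Let $\delta>0$. Over $\{|x|<\frac1{10}\}$, the support of $\cR$ lies in $\{t\le0.3+2\delta\}$. We may thus extend $\cR$ by zero to $A\times\{|x|<\frac1{10}\}\times\R$, and this kernel computes $R(F)$. The map $\bS_{[0,\infty)}*\cR\to\cR$, with convolution in $t$, is an isomorphism, as one checks by (B) on each vertical line. So $\kappa_c$ is defined on $\cR$, and it induces $\kappa_c$ on $R(F)$. For $c=5\delta$, the supports of $\cR$ and $T_c\cR$ are disjoint, so $\kappa_c=0$. Finally $\ssu(R(F))\subset\ssu(F)^{2\delta}$, and Lemma \ref{lem: torsion} gives $R(F)\in\cC(W)$. The same lemma gives $T_{2\delta}F\sim_WF$.
\end{proof}

\begin{corollary}\label{cor: invertible}
There is $\delta_0>0$ with the following property. Suppose $K$ quantizes $g$, and both $g$ and $g^{-1}$ move points of $\overline{B(3)}$ by at most $\delta\le\delta_0$. Then $N(K)$ is a shift of $\bS$.
\end{corollary}
\begin{proof}
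Fix a test pair with $Q'\in\cC(B(\frac1{30}))$. Choose $\delta_0\le10^{-3}$ so that some open $W\supset\ssu(Q')^{8\delta_0}$ avoids $y$. Applying the proposition twice,
$$Q'=K^{-1}KQ'\ \sim_W\ N(K^{-1})\otimes KQ'\ \sim_W\ N(K^{-1})\otimes N(K)\otimes Q'.$$
Taking stalks at $y$ shows that $N(K)$ is an invertible spectrum, hence a shift of $\bS$.
\end{proof}

Being $0$-local is preserved by affine symmetries. So the proposition also gives:

\begin{corollary}\label{cor: unique}
Let $\Phi$ be $0$-local on $\cC(U)$. Each point of $U$ has a neighborhood $U'$ such that, on $\cC(U')$, we have $\Phi\simeq N\otimes(-)$ for some spectrum $N$. \qed
\end{corollary}

\section{Gapped specialization along contact homeomorphisms}

\begin{theorem}\label{thm: specialization}
Let $\varphi$ be a contact homeomorphism between open subsets of $V$. Each point of its domain has a neighborhood $U$ and an equivalence $\Phi:\cC(U)\to\cC(\varphi U)$ carrying $\cC(W)$ onto $\cC(\varphi W)$ for every open $W\subset U$.
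\end{theorem}
\begin{proof}
By affine symmetries, we may take the point and its image to be the origin. Choose contact embeddings $\varphi_k$ converging uniformly to $\varphi$ near the origin. By a degree argument, their inverses are eventually defined on a fixed neighborhood of the origin, and converge there to $\varphi^{-1}$ (see \cite[\S2]{CZ}). By the contact disk theorem \cite[Thm.~2.6.7]{Gei}, after restricting to a fixed smaller neighborhood, each $\varphi_k$ extends to the time one map of a compactly supported contact isotopy of $V$. We keep the name $\varphi_k$ for the extension, and let $K_k$ quantize it, by (C). The extensions need not converge.

Conjugate by a dilation and pass to a subsequence. We may then assume that for $l\ge k$, the maps $\varphi_k\varphi_l^{-1}$, $\varphi_k^{-1}\varphi_l$ and their inverses move points of $\overline{B(3)}$ by at most $\delta_k\le\delta_0$, where $\sum\delta_k<\infty$. Dropping finitely many terms, choose a neighborhood $U_0$ of the origin, with compact closure in the region of convergence, such that $\varphi_k(U_0)\subset B(\frac1{20})$ for all $k$.

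\vspace{1mm}
\emph{The limit.} By Corollary \ref{cor: invertible}, we may shift the $K_k$ one after another so that $N(K_kK_{k+1}^{-1})\simeq\bS$ for all $k$. Proposition \ref{prop: slab} then gives transformations $K_k\to T_{2\delta_k}K_{k+1}$ on $\cC(U_0)$. Put $s_k=2\sum_{i\ge k}\delta_i$, and define the colimit preserving functor
$$\Phi=\colim_k\,T_{-s_k}K_k:\ \cC(U_0)\longrightarrow\sh(X).$$
For open $W\subset U_0$ and $F\in\cC(U_0)$, we claim:
\begin{enumerate}
\item[(a)] $\Phi\,\cC(W)\subset\cC(\varphi W)$;
\item[(b)] $\ssu(\Phi F)\subset\varphi(\ssu(F))$;
\item[(c)] for any open $W'\supset\varphi(\ssu(F))$ and all large $k$, both maps $\Phi F\leftarrow T_{-s_k}K_kF\to K_kF$ have fiber in $\cC(W')$.
\end{enumerate}
It suffices to check (a) on $\cC(W_1)$ for $W_1$ relatively compact in $W$. There, all late terms of the colimit land in $\cC(\varphi W)$. For (b), apply (A) to the tails of the colimit. For (c), note that the fiber of the $k$-th transition map lies in $\cC(W')$ as soon as $W'$ contains $\varphi_{k+1}(\ssu(F))^{7\delta_k+s_k}$. This holds for all large $k$, which treats the first map. The second is Lemma \ref{lem: torsion}.

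The same construction, applied to shifts of the $K_k^{-1}$, gives a functor $\Phi'$ on some $\cC(U_0')$. It has the same properties with respect to $\varphi^{-1}$.

\vspace{1mm}
\emph{Invertibility.} By (a) and (b), the composite $\Phi'\Phi$ is defined and $0$-local near the origin. By Corollary \ref{cor: unique}, it is $N\otimes(-)$ on $\cC(U_1)$, for some spectrum $N$ and some neighborhood $U_1$ of the origin. We may assume $U_1\subset B(\frac1{20})\cap U_0$ and $\varphi(U_1)\subset U_0'$.

Take a test pair with $Q'\in\cC(U_2)$, where $U_2$ is relatively compact in $U_1$. Let $W\subset U_1$ be a neighborhood of $\ssu(Q')$ avoiding $y$. For large $k$, property (c) gives $\Phi Q'\sim_{\varphi W}K_kQ'$, through objects of $\cC(U_0')$. Enlarging $k$, we also have
$$\varphi^{-1}\varphi_k(\ssu(Q'))\subset W,\qquad\ssu(Q')^{7\delta_k}\subset W.$$
Now for $l\gg k$ and some integers $m,m'$,
$$\Phi'\Phi Q'\ \sim_W\ \Phi'K_kQ'\ \sim_W\ K_l^{-1}K_kQ'[m]\ \sim_W\ Q'[m'].$$
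The first relation is (a) for $\Phi'$, and the second is (c) for $\Phi'$. The third is Proposition \ref{prop: slab} with Corollary \ref{cor: invertible}. Taking stalks at $y$ gives $N\simeq\bS[m']$.

So $\Phi'\Phi$ is a shift near the origin. By symmetry, so is $\Phi\Phi'$. For any open $W$ in a small enough $U$, the functors $\Phi:\cC(W)\to\cC(\varphi W)$ and $\Phi':\cC(\varphi W)\to\cC(W)$ thus have invertible composites in both orders. Hence they are equivalences.
\end{proof}

\section{Exchanging factors}

Let $\sigma$ be the autoequivalence of $\sh(X)\otimes\sh(X)=\sh(X\times X)$ which exchanges the factors. We write $C_2$ for the group of order two and $\sgn$ for its sign representation. All actions on spectra are in the Borel sense. By (D), restricting kernels to the graph of $\sigma$ gives
\begin{equation}\label{eq: global}
\Nat(\id,\id)=\Gamma(X\times X,\bS)=\bS,\qquad\Nat(\id,\sigma)=\Gamma_{\Delta_X}(X\times X,\bS)=\bS^{-(n+1)\sgn}.
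\end{equation}

\subsection{Stalks}

For open $W,W'\subset V$, put $j=j_W\otimes j_{W'}$. This functor is fully faithful, since each factor is fully faithful with a colimit preserving right adjoint.

\begin{lemma}\label{lem: stalks}
Let $v,v'\in V$, and take colimits over neighborhoods $W\ni v$ and $W'\ni v'$.
\begin{enumerate}
\item The unit maps $\bS\to\colim\Nat(j_W,j_W)$ and $\bS\to\colim\Nat(j,j)$ are isomorphisms.
\item If $v=v'$, then $\Nat(\id,\sigma)\to\colim\Nat(j,\sigma j)$ is an isomorphism.
\item If $v\ne v'$, then $\colim\Nat(j,\sigma j)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be $\id$ or $\sigma$. By adjunction, $\Nat(j,gj)=\Nat(P_W\otimes P_{W'},g)$. Conjugate Lemma \ref{lem: cutoff} by affine symmetries centered at $v$ and $v'$, using the same one for both if $v=v'$. For any $W,W'$, we find smaller neighborhoods $W_1,W_1'$ and affine copies $C,C'$ of the cutoff functor, with maps
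$$P_{W_1}\otimes P_{W_1'}\longrightarrow C\otimes C'\longrightarrow P_W\otimes P_{W'}\longrightarrow\id.$$
The composite of the first two is the canonical map, as it lies over the identity. So for (1) and (2), it suffices to show that $\Nat(\id,g)\to\Nat(C\otimes C',g)$ is an isomorphism. This gives injectivity of the map to the colimit on homotopy groups, and the factorization then gives surjectivity.

In its affine coordinates, the kernel of $C$ is the constant sheaf on
$$\{(z,y)\ :\ z\in A,\ y-z\in\gamma\cap\{t<1\}\}.$$
Its restriction to the diagonal is $\bS_A$. Hence $\Nat(C,\id)=\Gamma(A,\bS)$, and $\Nat(C\otimes C',\id)$ is the sections of $\bS$ over a product of two copies of $A$. These sets are contractible, which proves (1).

Since $\gamma\cap-\gamma=\{0\}$, the restriction of the kernel of $C\otimes C$ to the graph of $\sigma$ is the constant sheaf on the diagonal $\Delta_A\subset X\times X$. Hence $\Nat(C\otimes C,\sigma)=\Gamma_{\Delta_A}(A\times A,\bS)$. The restriction map from \eqref{eq: global} is an isomorphism, which proves (2).

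For (3), take $W,W'$ with disjoint closures. Then $P_W$ kills $\cC(W')$, by Corollary \ref{cor: supports}. So $(P_W\otimes P_{W'})\sigma j=0$, and therefore $\Nat(j,\sigma j)=0$.
\end{proof}

\subsection{A square root of the normal fibration}

Let $L$ and $L'$ be locally constant sheaves of spectra on a space $Y$, whose stalks are spheres of dimensions $d$ and $d'$. A map $L\to L'$ is a section of $L'\otimes L^{-1}$. Pulling back the Thom class, we get its \emph{Euler class} in $H^{d'-d}(Y;\F_2)$. Euler classes are multiplicative under composition and tensor product. We view objects with a $C_2$-action as living on $Y\times BC_2$, and write $H^*(BC_2;\F_2)=\F_2[\theta]$.

Now let $U$ be a topological manifold of dimension $2n+1$, with diagonal $\iota:U\to U\times U$. Put
$$\nu=\iota^!\,\bS_{U\times U}.$$
This is a locally constant sheaf of spheres of dimension $-(2n+1)$, on which $C_2$ acts by exchange. Forgetting the action, it is the inverse of the tangent spherical fibration.

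\begin{definition}
A \emph{halving} on $U$ is a pair $(\cA,b)$. Here $\cA$ is a locally constant sheaf of spheres of dimension $-(n+1)$ with a $C_2$-action, and $b:\cA\otimes\cA\to\nu$ is an equivariant map whose Euler class at each point is $\theta$.
\end{definition}

\begin{definition}
A \emph{category over} $U$ is a presentable stable $\infty$-category $\mathcal D$, with an increasing family of full subcategories $\mathcal D(W)$ indexed by the open $W\subset U$, such that $\mathcal D(U)=\mathcal D$. An equivalence of such is an equivalence carrying each $\mathcal D(W)$ onto its counterpart. The restriction to an open $U'\subset U$ is $\mathcal D(U')$. An open embedding $\chi:U\to V$ gives the example $\cC_\chi(W)=\cC(\chi W)$.
\end{definition}

\begin{proposition}\label{prop: halving}
A category over $U$ which is equivalent to some $\cC_\chi$ determines a halving on $U$. The construction is functorial for equivalences and for restriction.
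\end{proposition}
\begin{proof}
Let $\sigma$ be the exchange of factors on $\mathcal D\otimes\mathcal D$, and let $j:\mathcal D(W)\otimes\mathcal D(W')\to\mathcal D\otimes\mathcal D$ be the inclusion. Sheafify
$$W\times W'\mapsto\Nat(j,j),\qquad W\times W'\mapsto\Nat(j,\sigma j)$$
to get sheaves $\cA_1$ and $\cA_\sigma$ on $U\times U$. Composing $j\to\sigma j$ with the image under $\sigma$ of a second such map gives a product
$$\cA_\sigma\otimes\cA_\sigma\longrightarrow\cA_1.$$
The group $C_2\times C_2$ acts on functors by exchanging factors in the source and in the target. The family of functors $j$ is fixed by the diagonal subgroup, which commutes with the action on the target. So the two sheaves, the product, and the unit $\bS\to\cA_1$ are equivariant for the exchange on $U\times U$.

All this uses only the subcategories $\mathcal D(W)$ and the symmetric monoidal structure on presentable categories. It is therefore functorial for equivalences. It is compatible with restriction because $\mathcal D(U')^{\otimes2}\to\mathcal D^{\otimes2}$ is fully faithful.

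What remains are properties, which we may check for $\mathcal D=\cC_\chi$. By Lemma \ref{lem: stalks}, the unit $\bS\to\cA_1$ is an isomorphism. By the same lemma, $\cA_\sigma=\iota_*\cA$, where $\cA$ is constant with value $\Nat(\id,\sigma)=\bS^{-(n+1)\sgn}$. The product is then a map $\iota_*(\cA\otimes\cA)\to\bS_{U\times U}$. Let $b:\cA\otimes\cA\to\nu$ be its adjoint.

At a point, the composite of $b$ with the natural map $\nu\to\iota^*\bS=\bS$ is the product
$$\Nat(\id,\sigma)\otimes\Nat(\id,\sigma)\longrightarrow\Nat(\id,\id)$$
of the spectra \eqref{eq: global}. We compute it by evaluating on the skyscraper sheaf at a point of $\Delta_X$, which is fixed by $\sigma$. Evaluation is multiplicative, and is an isomorphism on $\Nat(\id,\id)$. On $\Nat(\id,\sigma)$, it is the map $\Gamma_{\Delta_X}(X\times X,\bS)\to\bS$ which forgets supports and takes the stalk. The normal bundle of $\Delta_X$ is $(n+1)\sgn$, so this map has Euler class $\theta^{n+1}$.

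Thus the composite has Euler class $\theta^{2n+2}\ne0$. It follows that the Euler class of $b$ is nonzero. It has degree $-(2n+1)+(2n+2)=1$, so it is $\theta$.
\end{proof}

\begin{example}
For a cosphere bundle $U=S^*Z$, the model to keep in mind is $\cA=\bS^{-TZ\otimes\sgn}$. Here $TU\oplus\R\simeq TZ\oplus TZ$, and $\nu\otimes\cA^{-2}=\bS^{\sgn}$. The extra line is the direction of the symplectization, on which contact homeomorphisms do not act. This is why $b$ is not an isomorphism, and why we keep track of the $C_2$-action.
\end{example}

\section{Maslov data and characteristic classes}

Let $M$ be a topological contact manifold. The transition maps are limits of orientation preserving embeddings, so $M$ is oriented. We write $\Pic(\bS)$ for the space of invertible spectra; its group of components is $\Z$.

\subsection{The Maslov fibration}

For $U\subset M$ open, let $\cG^{pre}(U)$ be the space of categories over $U$ which are equivalent to $\cC_\chi$ for some chart $\chi:U\to V$ of the atlas. We allow all equivalences between them. Restriction makes this a presheaf of spaces. Let $\cG$ be its sheafification.

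\begin{proposition}\label{prop: gerbe}
The sheaf $\cG$ is locally constant, with stalk $B\Pic(\bS)$.
\end{proposition}
\begin{proof}
It is locally nonempty, and any two sections are locally equivalent by Theorem \ref{thm: specialization}. So it suffices to show that $N\mapsto N\otimes(-)$ identifies the constant sheaf $\Pic(\bS)$ with the sheaf of automorphisms of $\cC_\chi$. Manifolds are hypercomplete, so we may check on stalks. We work in the chart.

Let $\Phi$ be an automorphism of $\cC(U)$ over $U$, and let $U'$ be relatively compact in $U$. For $F\in\cC(U')$, both $F$ and $\Phi F$ are microsupported in $\overline{U'}\subset U$. An open $W\subset U$ misses $\ssu(F)$ exactly when $F$ is right orthogonal to $\cC(W)$, and $\Phi$ preserves this condition. Thus $\Phi$ is $0$-local on $\cC(U')$.

By Corollary \ref{cor: unique}, near any point we have $\Phi\simeq N\otimes(-)$ and $\Phi^{-1}\simeq N'\otimes(-)$. Evaluating on a test pair shows that $N\otimes N'\simeq\bS$, and that $N$ is determined by the germ of $\Phi$. So our map is a bijection on components. It is an isomorphism on higher homotopy groups by Lemma \ref{lem: stalks}(1).
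\end{proof}

Together with Theorem \ref{thm: specialization}, this proves Theorem \ref{thm: intro local}. Locally constant sheaves of spaces on a manifold are the same as fibrations \cite[Thm.~A.4.19]{HA}. So $\cG$ is the sheaf of sections of a fibration
$$B\Pic(\bS)\longrightarrow E\longrightarrow M.$$
The fundamental groups of its fibers are canonically identified with $\Z$.

\begin{definition}
\emph{Maslov data} on $M$ is a section of $E$. The \emph{Maslov class} $\mu\in H^2(M;\Z)$ is the primary obstruction to such a section.
\end{definition}

The fibration depends only on the maximal atlas, so Theorem \ref{thm: maslov}(1) holds by construction.

\begin{remark}
A point of $\cG^{pre}(U)$ gives a presheaf of categories on $U$, by passing to the right adjoints of the inclusions. In a chart this is $\mush^{pre}$. Sheafifying, we get a map from $\cG$ to the stack of sheaves of categories. So Maslov data determines a sheaf of categories on $M$, locally isomorphic to $\mush$. This is the analogue of \cite[Thm.~1.1]{NS} for topological contact manifolds.
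\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: maslov}(2)]
Choose a good cover by smooth charts, so small that each transition map extends to the time one map of a compactly supported contact isotopy. Quantize these isotopies by (C). On a triple overlap, the composite quantizes an isotopy $g_s$ whose time one map is the identity near a given point. By Proposition \ref{prop: gerbe} it is a shift $[m]$ there, and the integers $m$ form a \v Cech cocycle for $\mu$.

To compute $m$, transport a simple sheaf along a smooth Legendrian $\Lambda$ through the point. Up to a universal sign, its shift changes by the Maslov index of the loop of Lagrangian planes $dg_s(T\Lambda)$ \cite[\S7.5]{KS}; see also \cite{Gui}. This index is twice the winding number of the complex determinant of the unitary part of $dg_s$. These winding numbers form a \v Cech cocycle for $c_1(\xi)$. We fix the sign of $\mu$ accordingly.
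\end{proof}

\subsection{Stiefel--Whitney classes}

Halvings are defined in terms of locally constant sheaves, so they themselves form a locally constant sheaf of spaces on $M$. Proposition \ref{prop: halving} gives a map to it from $\cG^{pre}$, and hence from $\cG$. In other words, over $E$ there is a pair $(\cA,b)$, where $b$ maps $\cA\otimes\cA$ to the pullback of $\nu$ and has Euler class $\theta$ at each point.

\begin{proposition}\label{prop: square}
Let $f:Y\to M$ be a map from a CW complex which lifts to $E$. Then $f^*w_2(M)$ is the square of a class in $H^1(Y;\F_2)$.
\end{proposition}
\begin{proof}
Pull back $(\cA,b)$ along the lift. On $Y\times BC_2$, consider $\cL=f^*\nu\otimes\cA^{-2}$. This is a stable spherical fibration of dimension one, and $b$ is a section of it. Its Euler class is $e=\theta+\alpha$, for some $\alpha\in H^1(Y;\F_2)$.

The Thom class $\mathsf U$ of $\cL$ satisfies $Sq\,\mathsf U=w(\cL)\,\mathsf U$. Pulling back along $b$, we get
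$$e+e^2=w(\cL)\,e.$$
Now $e$ is monic in $\theta$, so it is not a zero divisor in $H^*(Y;\F_2)[\theta]$. Hence $w(\cL)=1+e$. Restricting to $Y$ gives
$$f^*w(\nu)=w(\cA)^2\,(1+\alpha),$$
and in degree two, $f^*w_2(\nu)=w_1(\cA)^2$. Finally, $w(\nu)=w(M)^{-1}$ and $w_1(M)=0$, so $w_2(\nu)=w_2(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: maslov}(3)]
We may assume $M$ is connected. Represent the class $a$ by a map $f$ from a closed connected oriented surface $\Sigma$. Then $f^*\mu=0$. All further obstructions to lifting $f$ to $E$ lie in degrees at least three, so $f$ lifts. By Proposition \ref{prop: square}, $f^*w_2(M)$ is a square. On an orientable surface, every square of a degree one class vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: maslov}(3), the homomorphism $w_2:H_2(M;\Z)\to\Z/2$ factors through the image of $\mu:H_2(M;\Z)\to\Z$. This image is free, so the homomorphism lifts to $\Z$. By the universal coefficient theorem, $w_2$ then differs from the reduction of an integral class by an element of $\Ext(H_1(M;\Z),\Z/2)$. That element lifts to $\Ext(H_1(M;\Z),\Z)$. So $w_2$ is the reduction of an integral class, which is to say that $W_3(M)=0$.
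\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: existence}]
Darboux's theorem shows that (3) implies (1), and Theorem \ref{thm: main} shows that (1) implies (2).

Assume (2). The obstructions to a complex structure on $TM\oplus\R$ lie in $H^3(M;\Z)$ and, in dimension seven, in $H^7(M;\Z)$. The first is $W_3$, and a nonzero multiple of the second is $W_7$ \cite{Mas}. Since $W_7$ is torsion and $H^7(M;\Z)$ is free, both obstructions vanish. So $M$ is almost contact, and hence contact by \cite{BEM}. (Dimension three is classical, and dimension five was first proved in \cite{CPP}.)

Finally, the Wu manifold $SU(3)/SO(3)$ is simply connected, with $H_2=\Z/2$ and $w_2\ne0$. So it has $W_3\ne0$. The same holds for its product with $S^{2k}$, for each $k\ge1$.
\end{proof}

\end{document}
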